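# Causal effects from partially overlapping studies: identification and undecidability

Claude

*Autonomous unpublished manuscript*

## Abstract

Combining studies is often the only way to learn an effect that none of them measured. Given a causal diagram, and studies that each set some variables and record some others, one wants to know whether a target effect is determined. Do-calculus answers this question completely when every study records every observable variable. Whether it, or any other procedure, does so in general has been open. We show that no procedure does. We first give a four-variable chain and three observational studies for which the effect is identified by a Wald ratio, with no condition on instrument strength, although do-calculus cannot derive it. The argument extends to an exchange rule, based on stochastic interventions, that is complete whenever each variable has at most one child. We then prove that identifiability is undecidable once a single variable may have two children, even with no latent confounding and with studies that record at most two variables. Consequently, no system of mechanically checkable rules is both sound and complete for this problem.

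## 1 Introduction

Evidence about a causal system is usually spread over several studies. One trial randomizes a treatment and measures a biomarker, a cohort relates the biomarker to disease, and a second trial manipulates something else. Data fusion asks which effects such a collection determines (Bareinboim and Pearl, 2016). Its inputs are a causal diagram and distributions $P(X_S\mid do(X_T))$, where $T$ is what a study sets and $S$ is what it records.

The answer is known when each study records all observable variables that it does not set. With one observational study, the do-calculus of Pearl (1995) derives every identifiable effect (Huang and Valtorta, 2006; Shpitser and Pearl, 2006). The same holds for any collection of such experiments (Lee, Correa and Bareinboim, 2019; Kivva et al., 2022).

Much less is known when studies record different variables. Lee and Bareinboim (2020) formulated this problem of *partial observability* and gave a sufficient criterion and an algorithm, leaving completeness open. Lee and Shpitser (2020) obtained completeness when the recorded sets are ancestral. Tikka, Hyttinen and Karvanen (2021) built a search over do-calculus derivations that accepts arbitrary inputs, and is complete wherever do-calculus is. Recent work treats the separate task of verifying a proposed formula (Freni, Henckel and Weichwald, 2026). As far as we know, it has remained open whether do-calculus is complete under partial observability, and whether any complete algorithm exists.

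We answer both questions in the negative. Our argument, including its use of a Wald ratio, resembles the identification strategy of Rudolph, Sofrygin and van der Laan (2018). They replace the mechanism of a mediator by a draw from a specified distribution. An exclusion restriction then lets them recover the effect of interest as a ratio of two instrument effects, in the manner of Angrist, Imbens and Rubin (1996). We take the specified distribution from a *rival model that fits the same studies*. Exclusion restrictions then allow groups of mechanisms to be exchanged between the two models without changing the target. The shortest nontrivial sequence of exchanges gives a Wald ratio. Longer sequences give 1) a complete criterion when no variable has two children, and 2) an encoding of the word problem for finite groups when one variable does.

Several ingredients come from elsewhere. Changing one model into another in steps is the hybrid argument of cryptography (Goldwasser and Micali, 1984). The matrix identity in Section 4.1 is classical (Rao and Mitra, 1971). Related identities are used with proxy variables (Kuroki and Pearl, 2014; Miao, Geng and Tchetgen Tchetgen, 2018) and to predict correlations between variables never measured together (Tsamardinos, Triantafillou and Lagani, 2012). Word problems have been used to prove undecidability of a different question, implication between conditional independences (Kühne and Yashfe, 2022; Li, 2023).

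Section 2 gives notation. Section 3 defines identification and states the exchange rule. Section 4 shows what do-calculus misses and gives the complete criterion. Section 5 presents the undecidability theorem, Section 6 gives two illustrations, and Section 7 discusses limitations. The theorems are proved in the Appendix.

## 2 Notation and Structural Causal Model

Let $\mathcal G$ be a finite directed acyclic graph. A *model* gives each vertex $v$ a state space and a mechanism $p_v(x_v\mid x_{\mathrm{pa}(v)})$. Equivalently, $X_v=f_v(X_{\mathrm{pa}(v)},U_v)$ with independent errors $U_v$. For disjoint vertex sets $S$ and $T$,

$$
P(x_S\mid do(x_T))=\sum_{x_v:\ v\notin S\cup T}\ \prod_{v\notin T}p_v(x_v\mid x_{\mathrm{pa}(v)}). \tag{1}
$$

A *study* $(S,T)$ supplies this table for all $x_S$ and $x_T$. It is observational if $T=\emptyset$. A latent confounder is a vertex that appears in no study, so diagrams with bidirected edges are included. We write $\partial C$ for the parents of a set $C$ that lie outside $C$.

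Consider two models $\mathcal M^0,\mathcal M^1$ on the same state spaces. A *coloring* $\sigma$ assigns 0 or 1 to each vertex. The *hybrid* $\mathcal M^\sigma$ takes the mechanism of $v$ from $\mathcal M^{\sigma(v)}$. It is the result of stochastic interventions on $\mathcal M^0$ in which every vertex of color 1 is drawn according to $\mathcal M^1$. To *flip* a set on which $\sigma$ is constant is to reverse its color.

## 3 Estimand and Identification

An *instance* consists of $\mathcal G$, a finite list of studies, and a target $\Psi=P(X_{S^*}\mid do(X_{T^*}))$. We make the following assumptions:

1. Causal Markov property: all distributions are given by (1).
2. Positivity: every entry of every mechanism is positive.
3. No parametric restrictions: the state spaces are finite, and neither their sizes nor the mechanisms are otherwise constrained.

The target is *identified* if any two such models on the same state spaces that agree on all studies also agree on $\Psi$. As with do-calculus, the conclusion must hold for all state spaces.

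**Lemma 1 (exchange rule).** *Let $O\subseteq C$, and suppose that $\mathcal M^0$ and $\mathcal M^1$ agree on $P(X_O\mid do(X_{\partial C}))$. Suppose that $C\cap T=\emptyset$, and that no vertex of $C\setminus O$ lies in $S$ or has a child outside $C$. If $\sigma$ is constant on $C$, then flipping $C$ does not change $P(X_S\mid do(X_T))$ in the hybrid.*

*Proof.* In (1), the variables in $C\setminus O$ are summed out and occur only in the mechanisms of $C$. Summing over them first replaces these mechanisms by $P(x_O\mid do(x_{\partial C}))$, which is the same for both colors. $\square$

The condition on children is an exclusion restriction: $C$ affects the rest of the system only through $O$. The rule does not require any individual mechanism in $C$ to be identified.

## 4 Identification Procedures

We first show that do-calculus is incomplete. We then show that the exchange rule is complete for a class of diagrams that contains the counterexample.

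### 4.1 A Wald ratio that do-calculus cannot derive

Consider the chain $A\to Z\to M\to Y$. Three observational studies supply $P(A,M)$, $P(Z,M)$ and $P(Z,Y)$. The target is $P(Y\mid do(A))$. Write $K_{AM}$ for the matrix with entries $P(m\mid a)$, and define $K_{ZM}$ and $K_{ZY}$ likewise.

A *do-calculus derivation* starts from the studies and applies, finitely often, the three rules of do-calculus, marginalization, conditioning and the chain rule.

**Theorem 1.** *(a) The target is identified. For any matrix $K_{ZM}^-$ satisfying $K_{ZM}K_{ZM}^-K_{ZM}=K_{ZM}$, it equals $K_{AM}K_{ZM}^-K_{ZY}$.*

*(b) No do-calculus derivation yields the target, even when all four variables are binary.*

For binary variables, let $\delta$ denote a risk difference. Part (a) gives

$$
\delta_{AY}=\delta_{AM}\,\frac{\delta_{ZY}}{\delta_{ZM}}, \tag{2}
$$

with $\delta_{AY}=0$ when $\delta_{ZM}=0$. The fraction is the Wald ratio for the effect of $M$ on $Y$, with $Z$ as the instrument. No relevance assumption is needed, because the effect of $A$ must pass through the arrow $Z\to M$. If the first stage vanishes, so does the target.

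### 4.2 A complete procedure when each variable has at most one child

Suppose that every vertex of $\mathcal G$ has at most one child. A *block* is a set $C$ with a distinguished vertex, its *top*, such that every other vertex of $C$ has its child in $C$.

A pair $(S,T)$ has one block for each $v\in S$. This block consists of $v$ and all vertices with a directed path to $v$ that avoids $S\cup T$ except at $v$. The procedure is as follows.

1. List the blocks of all the studies.
2. For each block $Q$ of the target, color all of $Q$ with 0.
3. Determine whether the coloring that is 1 on all of $Q$ can be reached by repeatedly flipping listed blocks. A block may be flipped when it is contained in $Q$ and currently has a single color.

**Theorem 2.** *The target is identified if and only if step 3 succeeds for every block of the target. In particular, identifiability in this class is decidable in polynomial space.*

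On chains, the criterion reduces to connectivity.

**Corollary 1.** *Let $\mathcal G$ be $X_0\to\cdots\to X_n$, and let $a<b$. Form an undirected graph on $\{a,\dots,b\}$ by joining $i<j$ when $\{X_{i+1},\dots,X_j\}$ is a block of some study. Then $P(X_b\mid do(X_a))$ is identified if and only if $a$ and $b$ are connected.*

The connecting path may move backward along the chain. In Theorem 1 it is $A,M,Z,Y$.

## 5 Undecidability

### 5.1 Overview

We use two published results.

* **Slobodskoi (1981); see also Bridson and Wilton (2015).** No algorithm decides, given a finite group presentation and a word, whether that word is trivial in every finite quotient of the group.
* **Malcev (1940).** In a finitely generated group of invertible matrices over a field, every nonidentity element remains nontrivial in some finite quotient.

We put a presentation and word in the following form. There is a finite set $\Sigma$ with distinguished elements $e$ and $\xi$, and a set $\mathcal R\subseteq\Sigma^3$. The group is

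$$
\Gamma=\langle\,\Sigma\mid gh=k\ \text{ for }(g,h,k)\in\mathcal R\,\rangle ,
$$

and $\xi$ represents the word. We require that $(e,e,e)\in\mathcal R$, that each $g$ has some $g'$ with $(g,g',e)\in\mathcal R$, and that $(\xi,\xi,\xi')\in\mathcal R$ for some $\xi'$. This form can always be computed. One adds symbols for the identity, the prefixes of the relators and of the word, the square of the word, and the inverses of all symbols, together with their defining products.

**The diagram.** Six variables are joined by the arrows

$$
W\to V\to V'\to Y,\qquad W\to W'\to Y,\qquad A\to Y .
$$

In addition, $V$ has a set $\Lambda$ of parents and $Y$ has a set $\Lambda'$ of parents. These are disjoint sets of roots, each with one child. For every $g\in\Sigma$ there are roots $\lambda_g\in\Lambda$ and $\lambda'_g\in\Lambda'$, and further roots are introduced below. Only $W$ has two children. The target is $P(Y\mid do(A))$.

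**The studies.** Two studies supply $P(W,W')$ and $P(V'\mid do(V))$. Each remaining study is specified by sets $D\subseteq\Lambda$ and $D'\subseteq\Lambda'$, and has one of two types:

$$
\text{I: }\ P\big(Y\mid do(A,W,W',X_D,X_{D'})\big),\qquad
\text{II: }\ P\big(V,Y\mid do(A,V',X_D,X_{D'})\big).
$$

A *link* of length $\ell$ from $(u_0,u_0')$ to $(u_\ell,u'_\ell)$ introduces new roots $u_1,\dots,u_{\ell-1}\in\Lambda$ and $u'_1,\dots,u'_{\ell-1}\in\Lambda'$, used by no other link. It consists of $\ell$ studies of the same type, with

$$
D=\{u_{j-1},u_j\},\qquad D'=\{u'_{j-1},u'_j\},\qquad j=1,\dots,\ell .
$$

We include the links in Table 1. We also include one *final study*, of type I, with $D=\{\lambda_\xi\}$ and $D'=\{\lambda'_e\}$.

**Table 1.** Links used in the reduction.

| Row | One link for | Type | Length | From | To |
|---|---|---|---|---|---|
| 1 | each $(g,h,k)\in\mathcal R$ | I | 4 | $(\lambda_g,\lambda'_h)$ | $(\lambda_k,\lambda'_e)$ |
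| 2 | each $g\in\Sigma$ | I | 4 | $(\lambda_g,\lambda'_e)$ | $(\lambda_e,\lambda'_g)$ |
| 3 | each $g\in\Sigma$ | II | 4 | $(\lambda_e,\lambda'_g)$ | $(\lambda_g,\lambda'_e)$ |
| 4 | the symbol $e$ | I | 3 | $(\lambda_e,\lambda'_e)$ | $(\lambda_e,\lambda'_e)$ |

Drawing the roots in $D\cup D'$ from either of two rival models turns each study into matrix equations. Row 1 encodes multiplication in $\Gamma$. Rows 2 and 3 move a group element around the undirected cycle of the diagram. Row 4 has odd length, and connects one model to the other.

### 5.2 Results

**Theorem 3.** *In this instance, $P(Y\mid do(A))$ is identified if and only if $\xi$ is trivial in every finite quotient of $\Gamma$. Hence identifiability under partial observability is undecidable. This holds for instances in which every variable appears in some study, only one variable has more than one child, and each study records at most two variables and sets at most seven.*

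Theorem 1 leaves room for repairing do-calculus with further rules. Theorem 3 rules this out.

**Corollary 2.** *(a) The identified instances are not recursively enumerable. Thus no proof system with finite, mechanically checkable derivations certifies exactly the identified instances.*

*(b) No computable function of the instance bounds the state-space sizes needed to exhibit a failure of identification.*

The same conclusions hold for any data fusion problem that contains this one, such as those that also allow conditional inputs, selection bias or several populations.

## 6 Illustration

**Three observational studies.** Let $A$ be an encouragement, $Z$ an exposure, $M$ a biomarker and $Y$ an outcome, forming the chain of Section 4.1. Suppose that the three studies give $\delta_{AM}=0.30$, $\delta_{ZM}=0.50$ and $\delta_{ZY}=0.20$. Then (2) gives $\delta_{AY}=0.12$. No study recorded the encouragement together with the exposure or the outcome.

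**Four factorial experiments.** Let $Y$ have three independent causes $X_1,X_2,X_3$. Four experiments record only $Y$. They set $\{X_1\}$, $\{X_1,X_2\}$, $\{X_2,X_3\}$ and $\{X_1,X_3\}$, respectively. The target is the distribution of $Y$ under no intervention.

Each experiment permits flipping $Y$ together with the causes it leaves unset. Write colorings in the order $(Y,X_1,X_2,X_3)$. Using the four experiments in turn, and then the first again, gives

$$
0000\to1011\to0010\to1110\to0100\to1111 .
$$

By Theorem 2 the target is identified, although no study records the natural value of any cause. The three middle steps are the device used in row 4 of Table 1.

## 7 Conclusion

We have shown that do-calculus is incomplete for combining partially overlapping studies, and that no algorithm or effective calculus is complete. When each variable has at most one child, exchanging mechanisms between rival models accounts for every identified effect. Allowing one variable a second child makes the problem undecidable. In practice, the failure of a do-calculus search on such inputs should not be reported as a proof that an effect is unidentified.

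The results have limits. Undecidability concerns unrestricted state spaces. For fixed sizes the question is decidable by real quantifier elimination, although Theorem 1 shows that do-calculus is still incomplete. Our reduction also uses experiments, and we do not know whether the problem is decidable when every study is observational.

Finally, we have not addressed estimation. The functional in (2) is not differentiable where the first stage vanishes, so inference near that point will require more care than the usual delta method.

## Appendix A. Proof of Theorem 1

**(a)** Let $K_1,K_2,K_3$ be the transition matrices of the three arrows. By positivity, the studies determine $K_{AM}=K_1K_2$, $K_{ZM}=K_2$ and $K_{ZY}=K_2K_3$. The target is

$$
K_1K_2K_3=K_1K_2K_2^-K_2K_3=K_{AM}K_{ZM}^-K_{ZY}.
$$

In terms of exchanges, a rival model with primed matrices satisfies

$$
K_1K_2K_3=K_1'K_2'K_3=K_1'K_2K_3=K_1'K_2'K_3'.
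$$

**(b)** Each step of a derivation equates two probabilities, or forms a finite sum, product or quotient of probabilities already derived. Every denominator is positive by Assumption 2. The resulting formula is therefore differentiable, as a function of the study tables, at the tables of every model.

Let all variables take values $\pm1$, with $A$ uniform. Give arrow $i$ the transition probabilities $(1+r_iss')/2$ from $s$ to $s'$, where $|r_i|<1$. The study tables are

$$
\frac{1+r_1r_2\,am}{4},\qquad \frac{1+r_2\,zm}{4},\qquad \frac{1+r_2r_3\,zy}{4},
$$

and $P(y\mid do(a))=(1+r_1r_2r_3\,ay)/2$. A derivation would thus give a function $\phi$, differentiable at the origin, with

$$
\phi(r_1r_2,\ r_2,\ r_2r_3)=r_1r_2r_3 .
$$

Differentiating in $r_2$ at zero gives $c_1r_1+c_2+c_3r_3=r_1r_3$ for all $r_1,r_3\in(-1,1)$, where $(c_1,c_2,c_3)=\nabla\phi(0)$. This is impossible. $\square$

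## Appendix B. Proofs of Theorem 2 and Corollary 1

### B.1 Reduction to blocks

For a block $C$ with top $v$, let $\kappa_C=P(X_v\mid do(X_{\partial C}))$. The blocks $C_v$, $v\in S$, of a pair $(S,T)$ are disjoint because each vertex has at most one child. Also $\partial C_v\subseteq S\cup T$. Vertices outside these blocks and outside $T$ are not parents of any block vertex, so they sum out of (1). Hence

$$
P(x_S\mid do(x_T))=\prod_{v\in S}\kappa_{C_v}(x_v\mid x_{\partial C_v}).
$$

Order $S$ topologically. By positivity, each factor is the conditional distribution of $X_v$ given the earlier members of $S$, under $do(x_T)$. Two models therefore agree on $(S,T)$ if and only if they agree on the kernels of all its blocks. This applies to the studies and to the target.

### B.2 Sufficiency

Let two models agree on the studies, and let $Q$ be a target block. By Lemma 1, with $O$ the top of the flipped block, each permitted flip preserves $\kappa_Q$ in the hybrid. If step 3 succeeds, the two models have the same $\kappa_Q$.

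### B.3 Necessity

Suppose that step 3 fails for $Q$. We let each variable carry an equivalence class of colorings, as in the automaton construction of Nerode (1958).

For $v\in Q$, let $Q_v$ consist of $v$ and its ancestors in $Q$. Let $\mathcal E_v$ be the set of colorings of $Q_v$, modulo flips of study blocks contained in $Q_v$. For $v\notin Q$, let $\mathcal E_v$ be a single point.

For $v\in Q$ and $c\in\{0,1\}$, define $\varphi_v^c:\prod_{u\in\mathrm{pa}(v)}\mathcal E_u\to\mathcal E_v$ as follows. Choose representative colorings of the disjoint sets $Q_u$, $u\in\mathrm{pa}(v)\cap Q$, give $v$ color $c$, and take the resulting class. This is well defined, since a flip inside $Q_u$ is also a flip inside $Q_v$.

Let $X_v=(e_v,s_v)\in\mathcal E_v\times\{\pm1\}$. In both models, vertices outside $Q$ are uniform and ignore their parents. For $v\in Q$, model $c$ has

$$
p_v^c(x_v\mid x_{\mathrm{pa}(v)})=\frac1{2|\mathcal E_v|}\Big\{1+\tfrac12\,s_v\prod_{u\in\mathrm{pa}(v)}s_u\cdot\mathbb 1\big[e_v=\varphi_v^c(e_{\mathrm{pa}(v)})\big]\Big\}.
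$$

These are positive probability kernels.

Take any block $C$ with top $v$, and expand the product of its mechanisms. Each term selects the set $N\subseteq C\cap Q$ of vertices that contribute their second summand. For $u\in C\setminus\{v\}$, summing over $s_u$ kills the term unless $u$ and its child are both in $N$ or both outside $N$. Since $C$ is connected, only $N=\emptyset$ and $N=C$ can survive.

If $C\not\subseteq Q$, it follows that $\kappa_C$ is uniform in both models. If $C\subseteq Q$, then

$$
\kappa_C^c=\frac1{2|\mathcal E_v|}\Big\{1+\eta_C\,s_v\prod_{u\in\partial C}s_u\cdot\mathbb 1\big[e_v=\varphi_C^c(e_{\partial C})\big]\Big\}.
$$

Here $\eta_C=2^{-|C|}\prod_{u\in C\setminus\{v\}}|\mathcal E_u|^{-1}$, and $\varphi_C^c$ is the composition of the maps $\varphi_u^c$, $u\in C$. It returns the class obtained by coloring all of $C$ with $c$ and using representatives on the rest of $Q_v$.

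For a study block $C\subseteq Q$, flipping $C$ preserves the class, so $\varphi_C^0=\varphi_C^1$. The models therefore agree on every study. The values $\varphi_Q^0$ and $\varphi_Q^1$ are the classes of the two constant colorings, which differ by assumption. So the models disagree on the target.

Finally, step 3 is a reachability problem on bit strings of length $|Q|$. It is decidable in polynomial space by the theorem of Savitch (1970). $\square$

### B.4 Chains

For $a\le i\le b$, let $\sigma_i$ give color 1 to $X_{a+1},\dots,X_i$ and color 0 to $X_{i+1},\dots,X_b$. An edge $\{i,j\}$ permits a flip between $\sigma_i$ and $\sigma_j$. A path from $a$ to $b$ therefore makes step 3 succeed.

Conversely, a successful sequence flips each of $X_{a+1},\dots,X_b$ an odd number of times. In the multigraph of the edges it uses, exactly $a$ and $b$ then have odd degree. They must lie in the same component. $\square$

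## Appendix C. Proofs of Theorem 3 and Corollary 2

### C.1 If $\xi$ is trivial in every finite quotient, the target is identified

Let $\mathcal M^0,\mathcal M^1$ agree on the studies, and fix values $a$ of $A$ and $y$ of $Y$. The matrices $J(w,w')=P(w,w')$ and $L(v,v')=P(v'\mid do(v))$ are common to both models.

For $U\subseteq\Lambda$, let $K_U^c(w,v)$ be the mechanism of $V$ in model $c$, averaged over $X_\Lambda$. In this average, roots in $U$ are drawn from model $1-c$ and all other roots from model $c$. Define $N^c_{U'}(v',w')$ in the same way from the probability of $Y=y$ given $A=a$, for $U'\subseteq\Lambda'$. Put

$$
F_U^c=K_U^cL,\qquad G_{U'}^c=N_{U'}^cJ^\top .
$$

By (1), the target in model $c$ is

$$
P^c(y\mid do(a))=\operatorname{tr}(F^c_\emptyset G^c_\emptyset). \tag{3}
$$

**Step 1: equations from the studies.** For fixed $x_D,x_{D'}$, a type I study supplies the matrix $KLN$, and a type II study supplies $NJ^\top K$. In these products, the roots not set by the study are averaged out.

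Take $U\subseteq D$ and $U'\subseteq D'$. Average the common table over the roots that were set, drawing $U\cup U'$ from model $1-c$ and the rest from model $c$. From the standpoint of model $1-c$, the roots drawn from its rival are $(D\setminus U)\cup(D'\setminus U')$. Multiplying on the right by $J^\top$ for type I, or by $L$ for type II, gives

$$
\begin{aligned}
\text{type I:}\quad &F^c_UG^c_{U'}=F^{1-c}_{D\setminus U}\,G^{1-c}_{D'\setminus U'},\\
\text{type II:}\quad &G^c_{U'}F^c_U=G^{1-c}_{D'\setminus U'}\,F^{1-c}_{D\setminus U}.
\end{aligned}\tag{4}
$$

Abbreviate $F_g^c=F^c_{\{\lambda_g\}}$ and $G_g^c=G^c_{\{\lambda'_g\}}$. Apply (4) along a link, with $U=\{u_{j-1}\}$ and $U'=\{u'_{j-1}\}$. The superscript changes at each step. Rows 1–3 have even length, so for each $c$ they give

$$
F^c_gG^c_h=F^c_kG^c_e\quad\big((g,h,k)\in\mathcal R\big),\qquad F^c_gG^c_e=F^c_eG^c_g,\qquad G^c_gF^c_e=G^c_eF^c_g. \tag{5}
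$$

Row 4, and the final study with $U=U'=\emptyset$, give

$$
F_e^0G_e^0=F_e^1G_e^1,\qquad F^c_\emptyset G^c_\emptyset=F_\xi^{1-c}G_e^{1-c}. \tag{6}
$$

**Step 2: a representation of $\Gamma$.** Fix $c$ and drop it from the notation. Let $H_g=F_gG_e$. By (5),

$$
H_gH_e=F_eG_gF_eG_e=F_eG_eF_gG_e=H_eH_g .
$$

For $(g,h,k)\in\mathcal R$, (5) also gives

$$
H_gH_h=F_gG_hF_eG_e=F_kG_eF_eG_e=H_kH_e. \tag{7}
$$

The state space of $W$ is finite. The space on which these matrices act therefore splits as $\mathcal N\oplus\mathcal I$, where $\mathcal N$ and $\mathcal I$ are the kernel and image of a sufficiently high power of $H_e$. The matrix $H_e$ is nilpotent on $\mathcal N$ and invertible on $\mathcal I$. Each $H_g$ commutes with $H_e$, so it preserves both subspaces.

On $\mathcal N$, the matrix $H_\xi^2=H_{\xi'}H_e$ is nilpotent, because its factors commute and $H_e$ is nilpotent. Thus $H_\xi$ and $H_e$ both have trace zero there.

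On $\mathcal I$, put $\pi(g)=H_gH_e^{-1}$. Then $\pi(e)=I$, and (7) gives $\pi(g)\pi(h)=\pi(k)$ for all triples in $\mathcal R$. The triples $(g,g',e)$ show that each $\pi(g)$ is invertible. So $\pi$ is a finite-dimensional representation of $\Gamma$. If $\pi(\xi)\ne I$, Malcev's theorem would give a finite quotient of $\Gamma$ in which $\xi$ is nontrivial. Hence $H_\xi=H_e$ on $\mathcal I$.

Adding the traces on the two subspaces gives $\operatorname{tr}H_\xi^c=\operatorname{tr}H_e^c$ for both $c$.

**Step 3: the target.** By (3), (6) and Step 2,

$$
P^0(y\mid do(a))=\operatorname{tr}H_\xi^1=\operatorname{tr}H_e^1=\operatorname{tr}H_e^0=\operatorname{tr}H_\xi^0=P^1(y\mid do(a)).
$$

### C.2 If $\xi$ is nontrivial in a finite quotient, the target is not identified

Let $\rho$ be the direct sum of two copies of the regular representation of that quotient, and let $n$ be its dimension. Then $\operatorname{tr}\rho(\xi)=0$.

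**Step 1: every $\rho(m)$ is a commutator.** We have $\rho(m)=r\oplus r$ for a permutation matrix $r$. A permutation is conjugate to its inverse, so $\rho(m)$ is conjugate to $r\oplus r^{-1}$. The latter is the commutator of $r\oplus I$ with the matrix that swaps the two summands. Hence $\rho(m)=pqp^{-1}q^{-1}$ for some permutation matrices $p,q$.

**Step 2: matrices satisfying all the study equations.** We construct $n\times n$ matrices $\alpha_U^c$ for $U\subseteq\Lambda$ and $\beta^c_{U'}$ for $U'\subseteq\Lambda'$. Each study will have an invertible matrix $\gamma$ such that, for all $U\subseteq D$ and $U'\subseteq D'$,

$$
\begin{aligned}
\text{type I:}\quad&\alpha^1_{D\setminus U}=\alpha_U^0\gamma, &&\beta^1_{D'\setminus U'}=\gamma^{-1}\beta^0_{U'};\\
\text{type II:}\quad&\beta^1_{D'\setminus U'}=\beta^0_{U'}\gamma, &&\alpha^1_{D\setminus U}=\gamma^{-1}\alpha_U^0 .
\end{aligned}\tag{8}
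$$

These conditions imply (4) with $\alpha,\beta$ in place of $F,G$. We omit the braces around singletons.

*Initial values.* Set

$$
\alpha^0_{\lambda_g}=\beta^0_{\lambda'_g}=\rho(g),\qquad \alpha^1_{\lambda_g}=\beta^1_{\lambda'_g}=I,
$$

$$
\alpha^0_\emptyset=\beta^0_\emptyset=\beta^1_\emptyset=I,\qquad \alpha^1_\emptyset=\rho(\xi).
$$

The final study satisfies (8) with $\gamma=I$.

*Singletons along a link.* Consider a type I link of length 4, whose studies have matrices $\gamma_1,\dots,\gamma_4$. For singletons, (8) is the recursion

$$
\alpha^1_{u_j}=\alpha^0_{u_{j-1}}\gamma_j,\qquad \alpha^0_{u_j}=\alpha^1_{u_{j-1}}\gamma_j^{-1},\qquad
\beta^1_{u'_j}=\gamma_j^{-1}\beta^0_{u'_{j-1}},\qquad \beta^0_{u'_j}=\gamma_j\beta^1_{u'_{j-1}} .
$$

We use it to define the matrices at the new roots, and must check that it reaches the prescribed values at the far end. Put

$$
R_0=\gamma_1\gamma_2^{-1}\gamma_3\gamma_4^{-1},\qquad R_1=\gamma_1^{-1}\gamma_2\gamma_3^{-1}\gamma_4 .
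$$

The recursion gives $\alpha^c_{u_4}=\alpha^c_{u_0}R_c$ and $\beta^c_{u'_4}=R_c^{-1}\beta^c_{u'_0}$. The prescribed values are reached if $R_1=I$ and $R_0=\rho(m)$, where $m=h$ in row 1 and $m=g^{-1}$ in row 2. Write $\rho(m)=pqp^{-1}q^{-1}$ by Step 1, and choose

$$
(\gamma_1,\gamma_2,\gamma_3,\gamma_4)=(p,\ q^{-1},\ p^{-1}q^{-1},\ I).
$$

Then $R_0=pqp^{-1}q^{-1}$ and $R_1=I$, as required.

Row 3 is the same calculation with $\alpha$ and $\beta$ interchanged and $m=g^{-1}$. In row 4, take every $\gamma_j$ and every singleton matrix to be $I$.

*Pairs.* The remaining cases of (8) have $U\in\{\emptyset,D\}$ or $U'\in\{\emptyset,D'\}$, for a study in a link. They define $\alpha_D^c$ and $\beta_{D'}^c$ from the matrices at $\emptyset$. No conflict arises, because each two-element set $D$ or $D'$ occurs in only one study.

Set all matrices not yet defined to zero. Then (8) holds for every study.

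**Step 3: two positive models.** In model $c$, let every root in $\Lambda\cup\Lambda'$ be Bernoulli with probability $(1+c)/3$. The two Bernoulli laws are linearly independent. Their products therefore form a basis for the signed measures on any finite binary cube.

It follows that there is a matrix-valued function $\alpha^c(x_\Lambda)$ whose mean is $\alpha_U^c$ when $U$ is drawn from model $1-c$ and $\Lambda\setminus U$ from model $c$, simultaneously for all $U$. Define $\beta^c(x_{\Lambda'})$ likewise.

Give $W,W',V,V'$ the state space $\{1,\dots,n\}\times\{\pm1\}$. Let $E$ be the $2n\times2n$ matrix with all entries $1/(2n)$. For an $n\times n$ matrix $B$, define

$$
\iota(B)\big((i,s),(j,s')\big)=\tfrac12\,ss'B_{ij}.
$$

The matrix $\iota(B)$ has zero row and column sums, and

$$
E^2=E,\qquad E\,\iota(B)=\iota(B)E=0,\qquad \iota(B)\iota(B')=\iota(BB'),\qquad \operatorname{tr}E=1,\qquad \operatorname{tr}\iota(B)=\operatorname{tr}B .
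$$

For $\varepsilon>0$, the remaining mechanisms of model $c$ are as follows.

* $W$ is uniform, and $A$ is a fair binary variable.
* The arrows $W\to W'$ and $V\to V'$ both have transition matrix $E+\varepsilon\iota(I)$.
* Given $x_\Lambda$, the transition matrix from $W$ to $V$ is $E+\varepsilon\iota(\alpha^c(x_\Lambda))$.
* $Y$ takes values $\pm1$. Given $v',w',a,x_{\Lambda'}$, the probability of $y$ is the $(v',w')$ entry of $n\{E+\varepsilon ay\,\iota(\beta^c(x_{\Lambda'}))\}$.

For small enough $\varepsilon$, these are positive probability kernels. The models agree on $P(W,W')$ and $P(V'\mid do(V))$, and $J=\{E+\varepsilon\iota(I)\}/(2n)$ is symmetric.

For a study with sets $D,D'$, let $\bar\alpha^c(x_D)$ and $\bar\beta^c(x_{D'})$ be the averages over the unset roots in model $c$. Its table in model $c$ is

$$
\text{type I: }\ n\big\{E+\varepsilon^3ay\,\iota(\bar\alpha^c\bar\beta^c)\big\},\qquad
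\text{type II: }\ \tfrac12\big\{E+\varepsilon^3ay\,\iota(\bar\beta^c\bar\alpha^c)\big\}.
$$

Draw $U\cup U'$ from model 1 and the rest of $D\cup D'$ from model 0. The mean of $\bar\alpha^0\bar\beta^0$ is then $\alpha^0_U\beta^0_{U'}$, and the mean of $\bar\alpha^1\bar\beta^1$ is $\alpha^1_{D\setminus U}\beta^1_{D'\setminus U'}$. For a type I study these are equal by (8). For a type II study the same holds with the factors reversed.

As $U,U'$ vary, these product laws form a basis for the signed measures on $\{0,1\}^{D\cup D'}$. The two tables therefore agree at every $(x_D,x_{D'})$, and the models agree on all studies.

On the other hand, (3) gives

$$
P^c(y\mid do(a))=\tfrac12\big\{1+\varepsilon^4ay\operatorname{tr}(\alpha^c_\emptyset\beta^c_\emptyset)\big\}.
$$

The trace is $n$ in model 0, and $\operatorname{tr}\rho(\xi)=0$ in model 1. Thus $A$ has a nonzero effect on $Y$ in one model and no effect in the other. The target is not identified.

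The instance is computable from $(\Sigma,\mathcal R,e,\xi)$, and the restrictions listed in Theorem 3 hold by construction. Slobodskoi's theorem now gives undecidability. $\square$

### C.3 Proof of Corollary 2

Fix the sizes of all state spaces. The existence of two positive models that agree on the studies and differ on the target is a statement about finitely many polynomial equations and inequalities over the reals. It is therefore decidable (Tarski, 1951). Running through all sizes shows that the unidentified instances are recursively enumerable.

If the identified instances were also recursively enumerable, identifiability would be decidable, contradicting Theorem 3. A sound and complete proof system with mechanically checkable derivations would provide such an enumeration. This proves (a).

A computable bound on the required sizes would make the search over sizes finite, again giving a decision procedure. This proves (b). $\square$
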